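\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}

\begin{document}
\title{\bf\Large Every number in $[4/9,1]$ is a Tur\'an density of triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A number $\alpha\in[0,1)$ is a non-jump for $r$-graphs if there are Tur\'an densities of families of $r$-graphs that exceed $\alpha$ by arbitrarily small amounts. Liu and Mubayi conjectured that every number in $[4/9,1)$ is a non-jump for $3$-graphs. We prove this by showing that each number in $[4/9,1]$ is the Tur\'an density of a family of $3$-graphs. We deduce that, for every $r\ge3$, each number in $[2r!/r^r,1]$ is the Tur\'an density of a family of $r$-graphs. The proof combines a stability lemma for cones over partial Steiner triple systems with an explicit Cantor set of Tur\'an densities.

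\medskip

\textbf{Keywords}: hypergraph Tur\'an problem, non-jump, Lagrangian, partial Steiner triple system, stability.
\end{abstract}

\section{Introduction}

For a family $\mathcal F$ of $r$-graphs, write ${\rm ex}(n,\mathcal F)$ for the largest number of edges in an $n$-vertex $r$-graph with no subgraph in $\mathcal F$. The limit $\pi(\mathcal F)=\lim_{n\to\infty}{\rm ex}(n,\mathcal F)/\binom nr$ is its {\em Tur\'an density}. We study the set
\[
\Pi^{(r)}=\{\pi(\mathcal F)\colon \mathcal F\text{ is a family of $r$-graphs}\},
\]
where $\mathcal F$ may be infinite or empty. A number $\alpha\in[0,1)$ is a {\em jump} for $r$-graphs if $\Pi^{(r)}$ avoids $(\alpha,\alpha+c)$ for some $c>0$, and a {\em non-jump} otherwise.

The Erd\H{o}s--Stone--Simonovits theorem gives $\Pi^{(2)}=\{1-1/j\colon j\ge1\}\cup\{1\}$, so every number in $[0,1)$ is a jump for graphs. Erd\H{o}s \cite{E64} proved that all numbers in $[0,r!/r^r)$ are jumps for $r$-graphs, and he asked whether this extends to $[0,1)$. Frankl and R\"odl \cite{FR84} showed that it does not for any $r\ge3$. The problem since then has been to locate the jumps and the non-jumps.

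\subsection{Triple systems}

Baber and Talbot \cite{BT11} found two further intervals of jumps for $3$-graphs, the higher one being $[0.2871,8/27)$. Non-jumps have mostly been found one value or one sequence at a time. Examples are $5/9$ (Frankl, Peng, R\"odl and Talbot \cite{FPRT07}), $12/25$ (Yan and Peng \cite{YP}), $6(5\sqrt5-2)/121$ (Shaw \cite{S25}), and $4/9$ (Liu and Mubayi \cite{LM26}); see also \cite{GS26,HLYZ}. Pikhurko \cite{P14} proved that $\Pi^{(r)}$ is uncountable for $r\ge3$. The first intervals were obtained only recently.

\begin{theorem}[Liu--Pikhurko \cite{LP26}]\label{THM:LP}
For each $r\ge3$ there is $\delta_r>0$ with $[1-\delta_r,1]\subset\Pi^{(r)}$.
\end{theorem}

As its authors note, the constant $\delta_r$ given by the proof is very small. For $r=3$ a much longer interval has been predicted.

\begin{conjecture}[{Liu--Mubayi \cite[Conjecture 1.2, second assertion]{LM26}}]\label{CONJ}
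Every number in $[4/9,1)$ is a non-jump for $3$-graphs.
\end{conjecture}

Our main result confirms this conjecture.

\begin{theorem}\label{THM:main}
We have $[4/9-10^{-7},\,1]\subset\Pi^{(3)}$. In particular, Conjecture~\ref{CONJ} is true.
\end{theorem}

{\bf Remarks.}
\begin{itemize}
\item
There are only countably many finite families, so infinite families are needed to attain every value. By Theorem~\ref{THM:closure} below, the Tur\'an densities of finite families are dense in this interval.
\item
The first assertion of \cite[Conjecture 1.2]{LM26} is that all numbers below $4/9$ are jumps. Theorem~\ref{THM:main} shows in passing that this assertion fails. We claim no priority for this consequence, and we have not optimized the constant $10^{-7}$.
\end{itemize}

Our use of partial Steiner triple systems draws on the work of Liu \cite{L19} on cancellative triple systems. He studies a graph and a triple system on a common vertex set as a pair, with both densities under control. The extremal pairs consist of a balanced complete $k$-partite graph and a blowup of a Steiner triple system on its parts, and every nearly extremal pair is close to one of these. Our construction resembles such a pair, with the graph as the link of new vertices. The links in a partial Steiner triple system are matchings, and this leads to a weighted stability statement: the $k$ parts receive almost equal weights at every optimum (Lemma~\ref{LEMMA:stability}). Hence $3$-graphs placed inside different parts affect the density by comparable amounts, and they can be traded against one another to reach a prescribed value.

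Several other ideas come from earlier work. Cones over unions of Steiner triple systems are the construction of \cite{LM26}. Generating new densities by substitution and joins appears in \cite{G16,HLYZ,LP26,P14}. Giving different vertices different complete bipartite links on one set is the idea of the crossed blowups of \cite{HLLMZ}. The principle that a sum of sufficiently many suitable Cantor sets fills an interval goes back to Hall \cite{H47}; see also \cite{CHM97}.

\subsection{Higher uniformities}

Li, Liu and Mubayi \cite{LLM26} proved that $[r!/r^r,1]\subset\Pi^{(r)}$ for all large $r$, and it is reported in \cite{LL26} that $r\ge18$ suffices. The single number $2r!/r^r$ is known to be a non-jump for all $r\ge3$ \cite{LM26,S25}. We show that no jump lies above it.

\begin{theorem}\label{THM:all-r}
For every $r\ge3$ we have $[2r!/r^r,\,1]\subset\Pi^{(r)}$.
\end{theorem}

{\bf Remark.}
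Since $\Pi^{(r)}$ avoids $(0,r!/r^r)$, the left endpoint is best possible up to a factor of $2$. As far as we know, Theorem~\ref{THM:LP} was the best previous result on intervals ending at $1$ for $3\le r\le17$.

\medskip

Section~\ref{SEC:main} contains the proof of Theorem~\ref{THM:main}, and Section~\ref{SEC:all-r} derives Theorem~\ref{THM:all-r} from it. Section~\ref{SEC:remarks} records a further consequence and two questions.

\section{Proof of Theorem~\ref{THM:main}}\label{SEC:main}

\subsection{Preliminaries}

A {\em weighting} of a finite set is a nonnegative vector indexed by that set whose entries sum to $1$. For an $r$-graph $\cH$ let
\[
P_{\cH}(\bx)=r!\sum_{E\in\cH}\prod_{v\in E}x_v .
\]
The {\em Lagrangian} $\lambda(\cH)$ is the maximum of $P_{\cH}$ over all weightings of $V(\cH)$. The following is the only external result that the proofs need. For $r=2$ it follows from the Erd\H{o}s--Stone--Simonovits and Motzkin--Straus theorems.

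\begin{theorem}[Brown--Simonovits \cite{BS84}, Pikhurko \cite{P14}]\label{THM:closure}
Let $r\ge2$. The set $\Pi^{(r)}$ is the closure of the set of Lagrangians of finite $r$-graphs. Each such Lagrangian is the Tur\'an density of a finite family.
\end{theorem}

For $r\ge3$ and $x,c\in[0,1]$ define
\[
\varphi_r(x,c)=\max_{0\le a\le1}\left(xa^r+rca^{r-1}(1-a)\right).
\]
This function is continuous. The expression being maximized has derivative $r(x-c)$ at $a=1$, so
\begin{equation}\label{equ:increase}
\varphi_r(x,c)>x\quad\text{whenever }x<c.
\end{equation}
For $r=3$ and $x<c$ the maximum is at $a=2c/(3c-x)$, which gives
\begin{equation}\label{equ:phi3}
\varphi_3(x,c)=\frac{4c^3}{(3c-x)^2}.
\end{equation}

\begin{lemma}\label{LEMMA:pair}
Let $r\ge3$. If $x\in\Pi^{(r)}$ and $c\in\Pi^{(r-1)}$, then $\varphi_r(x,c)\in\Pi^{(r)}$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:pair}]
By Theorem~\ref{THM:closure} and continuity, we may assume that $x=\lambda(\cH)$ and $c=\lambda(\cG)$ for an $r$-graph $\cH$ and an $(r-1)$-graph $\cG$. On $V(\cH)\times V(\cG)$ take the blowup of $\cH$ defined by the first coordinate. Add one vertex whose link is the blowup of $\cG$ defined by the second coordinate.

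Suppose that the product set has weight $a>0$ and that its normalized marginals are $\bx$ and $\bx'$. The polynomial of the new $r$-graph then equals
\[
a^rP_{\cH}(\bx)+ra^{r-1}(1-a)P_{\cG}(\bx').
\]
Every pair $(\bx,\bx')$ arises from a product weighting, so the Lagrangian is $\varphi_r(x,c)$.
\end{proof}

Taking $r=3$, $x=0$ and $c=1-1/j$, we obtain
\begin{equation}\label{equ:sequence}
\frac49\left(1-\frac1j\right)\in\Pi^{(3)}\quad\text{for all integers }j\ge1.
\end{equation}

\begin{lemma}\label{LEMMA:extend}
Let $\alpha<\beta$ and $c\in\Pi^{(2)}$. If $[\alpha,\beta]\subset\Pi^{(3)}$ and $\varphi_3(\alpha,c)\le\beta$, then $[\alpha,c]\subset\Pi^{(3)}$.
\end{lemma}
\begin{proof}[Proof of Lemma~\ref{LEMMA:extend}]
As $\Pi^{(3)}$ is closed, there is a largest $\gamma$ with $[\alpha,\gamma]\subset\Pi^{(3)}$. By Lemma~\ref{LEMMA:pair}, all numbers between $\varphi_3(\alpha,c)\le\gamma$ and $\varphi_3(\gamma,c)$ lie in $\Pi^{(3)}$. Hence $\varphi_3(\gamma,c)\le\gamma$, and (\ref{equ:increase}) gives $\gamma\ge c$.
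\end{proof}

We now define the main construction. For $k\ge7$ and $0\le m\le k$ let $\cS_{k,m}$ be the $3$-graph on $[k]$ with edges $\{i,i+1,i+3\}$ for $1\le i\le m$, with addition modulo $k$. The differences $\pm1,\pm2,\pm3$ are distinct modulo $k$. Thus $\cS_{k,m}$ is a partial Steiner triple system, and each of its links is a matching with at most three edges.

\begin{definition}[Steiner cone]\label{DFN:cone}
Let $z\in\{0,2/9\}$ and $\by\in[0,4/9]^k$. For a weighting $(b,w_1,\dots,w_k)$ put
\[
Q=zb^3+6b\sum_{i<j}w_iw_j+\sum_{i\in[k]}y_iw_i^3+6\sum_{\{i,j,l\}\in\cS_{k,m}}w_iw_jw_l .
\]
Let $\mu_{k,m}(z,\by)$ be the maximum of $Q$ over all weightings.
\end{definition}

The function $\mu_{k,m}(z,\by)$ is continuous and nondecreasing in $\by$.

\begin{observation}\label{OBS:cone}
If $y_1,\dots,y_k\in\Pi^{(3)}$, then $\mu_{k,m}(z,\by)\in\Pi^{(3)}$.
\end{observation}

Indeed, by continuity we may assume that $y_i=\lambda(\cH_i)$, where the $\cH_i$ are vertex-disjoint. Let $\cH_0$ be a new vertex if $z=0$ and a new edge if $z=2/9$. Add all triples that meet $\cH_0$ and two different $\cH_i$ with $i\ge1$. For each $\{i,j,l\}\in\cS_{k,m}$, also add all triples that meet $\cH_i$, $\cH_j$ and $\cH_l$. The resulting $3$-graph has Lagrangian $\mu_{k,m}(z,\by)$.

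Finally, let
\[
\mu_\infty(z)=\max_{0\le b\le1}\left(zb^3+3b(1-b)^2\right)=\frac{2\left(1+\sqrt{1-z}\right)}{\left(2+\sqrt{1-z}\right)^2},
\]
where the maximum is attained at $b=1/(2+\sqrt{1-z})$. Thus
\begin{equation}\label{equ:mu-infty}
\mu_\infty(0)=4/9\quad\text{and}\quad 0.4531<\mu_\infty(2/9)<0.4532 .
\end{equation}

\subsection{Proof of Theorem~\ref{THM:main}}

The argument rests on two lemmas. The first says that a Steiner cone of large Lagrangian has many parts and that its optimal weightings are nearly balanced.

\begin{lemma}\label{LEMMA:stability}
Suppose that $\mu=\mu_{k,m}(z,\by)$ satisfies $\mu\ge4/9-10^{-5}$ and $\mu>\max_iy_i$. Let $(b,w_1,\dots,w_k)$ be a weighting that attains $\mu$, and let $w=\max_iw_i$. Then
\begin{itemize}
\item[(a)] $0.33\le b\le0.38$ and $0<w<0.02$;
\item[(b)] $w_i\ge0.8w$, and hence $w_i^3\ge w^3/2$, for every $i\in[k]$;
\item[(c)] $k\left(\mu_\infty(z)-\mu\right)\ge0.37$.
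\end{itemize}
\end{lemma}

The second provides a Cantor set in $\Pi^{(3)}$ with control at every scale. We write $|I|$ for the length of an interval $I$.

\begin{lemma}\label{LEMMA:cantor}
There are closed intervals $I_\omega\subset[3/8,2/5]$, indexed by the finite words $\omega$ over the alphabet $\{2,3\}$, with the following properties.
\begin{itemize}
\item[(a)] For the empty word, $|I_\emptyset|\ge5\cdot10^{-6}$.
\item[(b)] The intervals $I_{\omega2}$ and $I_{\omega3}$ lie in $I_\omega$ and contain its left and right endpoint, respectively. Both have length between $10^{-4}|I_\omega|$ and $|I_\omega|/2$.
\item[(c)] For every infinite word $s_1s_2\dots$, the unique point of $\bigcap_nI_{s_1\dots s_n}$ belongs to $\Pi^{(3)}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{THM:main} assuming Lemmas~\ref{LEMMA:stability} and~\ref{LEMMA:cantor}]
We begin by choosing a cone suited to a given target $t$. Write $u_+=\max\{u,0\}$.

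\begin{claim}\label{CLAIM:select}
Let $z\in\{0,2/9\}$ and $y^*\in[0,4/9]$. Suppose that $t\ge4/9-10^{-5}$ and $y^*<t<\mu_\infty(z)$. Then there are $k\ge0.37/(\mu_\infty(z)-t)$ and $m$ such that the function $\mu(\by)=\mu_{k,m}(z,\by)$ on $[0,y^*]^k$ has the following properties.
\begin{itemize}
\item[(a)] $\mu(y^*,\dots,y^*)\ge t$.
\item[(b)] If $\mu(\by)\ge t$, then $\sum_i(y^*-y_i)<12$.
\item[(c)] If $\mu(\by)\ge t$ and $\sum_i(y_i'-y_i)_+\ge2\sum_i(y_i-y_i')_+$, then $\mu(\by')\ge t$.
\end{itemize}
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:select}]
Put $\mu^*_{k,m}=\mu_{k,m}(z,(y^*,\dots,y^*))$. Taking all $w_i$ equal shows that $\mu^*_{k,0}\ge(1-1/k)\mu_\infty(z)$, which exceeds $t$ for large $k$. Let $(k,m)$ be the lexicographically least pair with $k\ge7$, $0\le m\le k$ and $\mu^*_{k,m}\ge t$. Then (a) holds, and Lemma~\ref{LEMMA:stability}(c) gives the bound on $k$. In particular, $k>8$ by (\ref{equ:mu-infty}).

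Suppose that $m=0$. Take an optimal weighting, and let $w'\le w''$ be the two smallest of $w_1,\dots,w_k$. Merge these two parts into one. This lowers $Q$ by at most $6bw'w''\le6b(w'')^2$. All $k-1$ parts now have weight at least $w''$, so inserting the edges of $\cS_{k-1,k-1}$ raises $Q$ by at least $6(k-1)(w'')^3$. By Lemma~\ref{LEMMA:stability},
\[
(k-1)w''\ge0.8(k-1)w\ge0.8(1-b-w)\ge0.48>b .
\]
Therefore $\mu^*_{k-1,k-1}\ge t$, contrary to the choice of $(k,m)$. So $m\ge1$ and $\mu^*_{k,m-1}<t$.

Now let $\mu(\by)\ge t$, and fix a weighting that attains $\mu(\by)$. By Lemma~\ref{LEMMA:stability}(b), the coefficient of each $y_i$ in $Q$ lies in $[w^3/2,w^3]$. Evaluating $Q$ for $\by'$ at the same weighting proves (c). If (b) failed, then raising every $y_i$ to $y^*$ would add at least $6w^3$ to $Q$, while deleting the last edge of $\cS_{k,m}$ would remove at most $6w^3$. This would give $\mu^*_{k,m-1}\ge t$, a contradiction.
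\end{proof}

We apply Claim~\ref{CLAIM:select} twice. The first application turns the Cantor set into a short interval.

\begin{claim}\label{CLAIM:short}
We have $[4/9-10^{-7},\,4/9]\subset\Pi^{(3)}$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:short}]
Since $\Pi^{(3)}$ is closed, it is enough to treat $4/9-10^{-7}\le t<4/9$. Apply Claim~\ref{CLAIM:select} with $z=0$ and $y^*=\max I_\emptyset$. Then $k\ge3.7\cdot10^6$.

Call a box $\prod_{i\in[k]}[\alpha_i,\beta_i]$ {\em good} if every side is one of the intervals $I_\omega$, the shortest side is at least $10^{-4}$ times as long as the longest, and
\[
\mu(\alpha_1,\dots,\alpha_k)<t\le\mu(\beta_1,\dots,\beta_k).
\]
As $k|I_\emptyset|>12$, the box $I_\emptyset^k$ is good by Claim~\ref{CLAIM:select}(a) and (b).

Given a good box, let $[\alpha_i,\beta_i]=I_\omega$ be a longest side, of length $L$. Write $I_{\omega2}=[\alpha_i,\beta']$ and $I_{\omega3}=[\alpha',\beta_i]$. We show that replacing $I_\omega$ by one of these two intervals gives a good box. The condition on the side lengths holds for both choices by Lemma~\ref{LEMMA:cantor}(b). If neither box is good, then
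\[
\mu(\alpha_1,\dots,\alpha',\dots,\alpha_k)\ge t>\mu(\beta_1,\dots,\beta',\dots,\beta_k),
\]
where $\alpha'$ and $\beta'$ are in position $i$. From the first vector to the second, coordinate $i$ decreases by at most $L$. The other coordinates all increase, by at least $(k-1)10^{-4}L\ge2L$ in total. This contradicts Claim~\ref{CLAIM:select}(c).

Repeating this step produces a nested sequence of good boxes. Each step at least halves a longest side, so the boxes shrink to a point $\by$, and $\mu(\by)=t$ by continuity. All coordinates of $\by$ lie in $\Pi^{(3)}$ by Lemma~\ref{LEMMA:cantor}(c). Observation~\ref{OBS:cone} now gives $t\in\Pi^{(3)}$.
\end{proof}

The second application combines the short interval with the sequence (\ref{equ:sequence}). It imitates the greedy expansion of a real number into unit fractions.

\begin{claim}\label{CLAIM:long}
We have $(4/9,\,0.453]\subset\Pi^{(3)}$.
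\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:long}]
Let $4/9<t\le0.453$, and apply Claim~\ref{CLAIM:select} with $z=2/9$ and $y^*=4/9$. By (\ref{equ:mu-infty}) we have $k\ge0.37/0.0088>42$. Put $N=10^7$ and
\[
Y=\left\{\frac49\left(1-\frac1j\right)\colon j\in[N]\right\}\cup\left[\frac49\left(1-\frac1N\right),\frac49\right].
\]
This set is compact, and it lies in $\Pi^{(3)}$ by (\ref{equ:sequence}) and Claim~\ref{CLAIM:short}. Let $\by$ be the lexicographically least element of the nonempty compact set $\{\by\in Y^k\colon\mu(\by)\ge t\}$. By Observation~\ref{OBS:cone}, it suffices to prove that $\mu(\by)=t$.

Assume that $\mu(\by)>t$. By continuity and minimality, no coordinate of $\by$ can be decreased by an arbitrarily small amount within $Y$. So $y_i=\frac49(1-1/j_i)$ with $j_i\in[N]$ for every $i$. Let $T_i=\sum_{l>i}1/j_l$. Claim~\ref{CLAIM:select}(b) gives $T_0<27$. Moreover,
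\begin{equation}\label{equ:greedy}
T_i<\frac{2}{j_i(j_i-1)}\quad\text{whenever }j_i\ge2.
\end{equation}
Otherwise we could replace $j_i$ by $j_i-1$ and raise all later coordinates to $4/9$. The new vector would be lexicographically smaller, and its value would be at least $t$ by Claim~\ref{CLAIM:select}(c).

Since $T_0<27$, there is $i\le27$ with $j_i\ge2$. Then $T_i<1$ by (\ref{equ:greedy}), and so $j_{i+1}\ge2$. If $j_{i+1}=2$, then $T_{i+1}=T_i-1/2$, and otherwise $T_{i+1}<1/3$ by (\ref{equ:greedy}). In both cases $T_{i+1}<1/2$.

In general, if $l<k$ and $T_l<1/n$ for an integer $n\ge2$, then $j_{l+1}\ge n+1$, and (\ref{equ:greedy}) gives $T_{l+1}<1/\binom{n+1}2$. Starting from $2$, the map $n\mapsto\binom{n+1}2$ produces
\[
3,\quad 6,\quad 21,\quad 231,\quad 26796,\quad 359026206 .
\]
Hence $T_{i+7}<1/N$. But $i+7\le34<k$, so $T_{i+7}\ge1/j_k\ge1/N$, a contradiction.
\end{proof}

We now know that $[4/9-10^{-7},0.453]\subset\Pi^{(3)}$. By (\ref{equ:phi3}),
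\[
\varphi_3\left(\frac49,\frac12\right)=\frac{162}{361}<0.453,\qquad
\varphi_3\left(\frac49,\frac23\right)=\frac{24}{49}<\frac12,\qquad
\varphi_3\left(\frac49,1\right)=\frac{324}{529}<\frac23 .
\]
Three applications of Lemma~\ref{LEMMA:extend} with $\alpha=4/9$ therefore move the right endpoint to $1/2$, then to $2/3$, and finally to $1$.
\end{proof}

\subsection{Proof of Lemma~\ref{LEMMA:stability}}

\begin{proof}[Proof of Lemma~\ref{LEMMA:stability}]
Put $a=\sum_iw_i=1-b$ and $\sigma=\sum_iw_i^2$, so the second term of $Q$ equals $3b(a^2-\sigma)$. Let $M_i$ be the link of $i$ in $\cS_{k,m}$, and set
\[
\ell_i=2\sum_{\{j,l\}\in M_i}w_jw_l\quad\text{and}\quad\tau_i=y_iw_i^2+\ell_i .
\]
Since $Q$ is a homogeneous cubic, each partial derivative of $Q$ at an optimal weighting is at most $3\mu$, with equality if the variable is positive. Thus
\begin{align}
zb^2+a^2-\sigma&=\mu\quad\text{if }b>0,\label{equ:KKT-b}\\
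2b(a-w_i)+\tau_i&\le\mu\quad\text{for all $i$, with equality if }w_i>0.\label{equ:KKT-w}
\end{align}
We have $w>0$ because $\mu>z$. Fix $p\in[k]$ with $w_p=w$, and write $\tau=\tau_p$. As $M_p$ is a matching with at most three edges,
\[
\ell_p\le\min\left\{(a-w)^2/2,\ \sigma-w^2,\ 6w^2\right\}.
\]
Consequently,
\begin{equation}\label{equ:tau}
\mu=2b(a-w)+\tau,\qquad \tau\le\sigma\le aw,\qquad \tau\le6.5w^2 .
\end{equation}

\begin{claim}\label{CLAIM:rough}
We have $w<0.21$ and $b>0$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:rough}]
The inequality $2be+e^2/2\le\frac23(b+e)^2$ holds for all real $b$ and $e$. With $e=a-w$ it gives
\[
\mu\le\tfrac23(1-w)^2+y_pw^2 .
\]
Since $y_p<\mu$, we get $w<1$ and $\mu(1+w)\le\frac23(1-w)$. As $\mu>0.44$, this forces $w<0.21$. If $b=0$, then (\ref{equ:tau}) gives $\mu\le w$, which is impossible.
\end{proof}

\begin{claim}\label{CLAIM:b}
We have $0.33\le b\le0.38$ and $w\le0.041$.
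\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:b}]
If $b=1/3-u$ with $u>0$, then (\ref{equ:tau}) and Claim~\ref{CLAIM:rough} give
\[
\mu\le2ab+w(a-2b)=\frac49-\frac{2u}3-2u^2+3uw\le\frac49-2u^2 .
\]
So $2u^2\le10^{-5}$, and it follows that $b\ge0.33$.

Next, add (\ref{equ:KKT-b}) to the equation in (\ref{equ:tau}) and use $\tau\le\sigma$. This gives $2\mu\le1-(1-z)b^2-2bw$, and hence
\[
\frac79b^2+2bw\le1-2\mu<0.1112 .
\]
Thus $b\le0.38$. Using $b\ge0.33$, we also get $w\le(0.1112-0.0847)/0.66<0.041$.
\end{proof}

By (\ref{equ:KKT-w}) and (\ref{equ:tau}), every $i\in[k]$ satisfies $2b(w-w_i)\le\tau\le6.5w^2$. Since $b\ge0.33$, we obtain
\begin{equation}\label{equ:balance}
w_i\ge(1-10w)w\quad\text{for all }i,\qquad\text{and so}\qquad\sigma\ge a(1-10w)w .
\end{equation}
Each vertex of $\cS_{k,m}$ has degree at most three. By the AM--GM inequality, the last two terms of $Q$ therefore sum to at most $(4/9+6)\sum_iw_i^3\le6.5w\sigma$. It follows that
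\begin{equation}\label{equ:deficit}
\mu_\infty(z)-\mu\ge(3b-6.5w)\sigma .
\end{equation}
The left side is less than $0.0088$ by (\ref{equ:mu-infty}). Claim~\ref{CLAIM:b} gives $3b-6.5w>0$, $3ab\ge0.66$ and $a\le0.67$. So (\ref{equ:balance}) and (\ref{equ:deficit}) imply
\[
(0.66-4.4w)(1-10w)w<0.0088 .
\]
The left side is log-concave on $[0.02,0.041]$ and exceeds $0.009$ at both endpoints. Hence $w<0.02$. This completes (a), and (b) follows from (\ref{equ:balance}) because $0.8^3>1/2$.

Finally, $\sigma\ge a^2/k$, and $3a^2b\ge0.438$ for $b\in[0.33,0.38]$. So (\ref{equ:deficit}) yields
\[
k\left(\mu_\infty(z)-\mu\right)\ge0.438-6.5\cdot0.02\cdot0.67^2>0.37,
\]
which is (c).
\end{proof}

\subsection{Proof of Lemma~\ref{LEMMA:cantor}}

We use a $3$-graph with many levels. The difficulty in such recursive constructions is that an optimal weighting may skip the less useful levels. We prevent this by giving each level a gain that is available only when the preceding level carries weight. The Lagrangian then obeys an exact recursion.

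\begin{proof}[Proof of Lemma~\ref{LEMMA:cantor}]
Let $J=[3/8,1/2]$. For $s\in\{2,3\}$ put $\kappa_s=\frac12(1-s^{-2})$, so $\kappa_2=3/8$ and $\kappa_3=4/9$. For $\psi\in J$ define
\[
g_s(\psi,h)=\kappa_s(1-h)^3+\frac32h(1-h)^2+\psi h^3
\quad\text{and}\quad
f_s(\psi)=\max_{0\le h\le1/2}g_s(\psi,h).
\]
Since $\kappa_s,\psi\le1/2$, we have
\begin{equation}\label{equ:g}
g_s(\psi,h)\le\frac12-\frac32h^2(1-h)\quad\text{for all }h\in[0,1].
\end{equation}
Also $g_s(\psi,0)=\kappa_s$, so $f_s$ maps $J$ into $J$.

Fix $n\ge1$ and $s_1,\dots,s_n\in\{2,3\}$. Take disjoint sets $V_0,\dots,V_n$, where $V_i$ is a copy of $R_i\times D_i\times\{0,1\}$. Here $R_0=[4]$ and $R_i=[s_i]$ for $i\ge1$, while $D_i=\{\frac12,\frac32,\dots,s_{i+1}+\frac12\}$ for $i<n$ and $D_n=\{\frac12\}$. We call the three coordinates of a vertex its {\em rank}, {\em position} and {\em side}. Let $\cL$ be the $3$-graph with the following edges:
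\begin{itemize}
\item[(E1)] $\{u,u',v\}$, where $u,u'\in V_i$ have different sides and $v\in V_j$ for some $j\ge i+2$;
\item[(E2)] $\{u,u',v\}$, where $u,u'\in V_i$, $v\in V_{i+1}$, and the rank of $v$ lies between the positions of $u$ and $u'$;
\item[(E3)] $\{u,v,v'\}$, where $u\in V_i$, $v,v'\in V_{i+1}$, and the position of $u$ lies between the ranks of $v$ and $v'$.
\end{itemize}
Two consecutive levels induce a blowup of an instance of the circle construction of Frankl and F\"uredi \cite{FF84}.

\begin{claim}\label{CLAIM:third}
We have $\lambda(\cL)\le1/3$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:third}]
We first check that the link of each vertex $u\in V_i$ is triangle-free. It induces a bipartite graph on every level, and this graph is empty on $V_i$ and on each $V_j$ with $j\ge i+2$. Every other edge of the link joins $V_i$ to $V_{i-1}$ or to some $V_j$ with $j>i$. So a triangle would consist of a vertex $u'\in V_i$ and two vertices that are both in $V_{i-1}$ or both in $V_{i+1}$.

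In the first case, the positions of these two vertices lie between the ranks of $u$ and $u'$. So the rank of $u$ does not separate these positions, and the two vertices are not adjacent in the link. The second case is the same with ranks and positions exchanged.

Now we use de Caen's argument \cite{dC83}. Fix a weighting $\bx$, and let $d_{uv}$ be the total weight of the vertices that complete $u,v$ to an edge. Since the links are triangle-free, the three pairs in an edge have disjoint neighborhoods, so their values of $d$ sum to at most $1$. Summing over ordered pairs, we get
\[
P_{\cL}(\bx)^2=\Big(\sum_{u,v}x_ux_vd_{uv}\Big)^2\le\sum_{u,v}x_ux_vd_{uv}^2\le\frac13P_{\cL}(\bx).\qedhere
\]
\end{proof}

\begin{claim}\label{CLAIM:two-levels}
Let $i<n$ and $s=s_{i+1}$, and suppose that $V_i$ and $V_{i+1}$ have weights $A$ and $B$. The edges inside $V_i\cup V_{i+1}$ contribute at most
\[
\frac32A^2B+\kappa_sB^3
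\]
to $P_{\cL}$. If $A\ge B$ and all ranks in $V_{i+1}$ have equal weight, then equality holds for some distribution of the weight of $V_i$ among its positions.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:two-levels}]
For $j\in[s]$ let $v_j$ be the weight of rank $j$ in $V_{i+1}$, and let $A/2+\xi_j$ be the weight of the positions smaller than $j$ in $V_i$. Put
\[
\eta_j=\frac12\Big(\sum_{l<j}v_l-\sum_{l>j}v_l\Big).
\]
The edges of type (E2) contribute $6\sum_jv_j(A^2/4-\xi_j^2)$. Those of type (E3) contribute
\[
6\sum_{j<l}v_jv_l(\xi_l-\xi_j)=12\sum_jv_j\xi_j\eta_j .
\]
If $[-B/2,B/2]$ is cut into consecutive intervals of lengths $v_1,\dots,v_s$, then $\eta_j$ is the midpoint of the $j$-th one. Integrating $t^2$ over $[-B/2,B/2]$ gives $B^3/12=\sum_j(v_j\eta_j^2+v_j^3/12)$. So the total contribution is
\[
\frac32A^2B+\frac12\Big(B^3-\sum_jv_j^3\Big)-6\sum_jv_j(\xi_j-\eta_j)^2 .
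\]
The bound follows from $\sum_jv_j^3\ge B^3/s^2$, which is tight when the $v_j$ are equal. If $A\ge B$, then the numbers $A/2+\eta_j$ form a nondecreasing sequence in $[0,A]$. Hence the positions can be weighted so that $\xi_j=\eta_j$ for all $j$.
\end{proof}

\begin{claim}\label{CLAIM:recursion}
The number $f_2\circ f_{s_1}\circ\dots\circ f_{s_{n-1}}(\kappa_{s_n})$ is the Lagrangian of a $3$-graph.
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:recursion}]
Put $s_0=2$. Let $\cL_i$ be the subgraph of $\cL$ induced on $V_i\cup\dots\cup V_n$, and let $\psi_i$ be the maximum of
\begin{equation}\label{equ:objective}
P_{\cL_i}(\bx)+\kappa_{s_i}\Big(\sum_{v\in V_i}x_v\Big)^3
\end{equation}
over all weightings of $V(\cL_i)$. Clearly $\psi_n=\kappa_{s_n}\in J$. We show by downward induction that $\psi_i=f_{s_i}(\psi_{i+1})$ for $i<n$.

Fix a weighting in which $V_i$ has weight $1-h$ and $V_{i+1}$ has weight $B$. The edges of type (E1) that meet $V_i$ contribute at most $\frac32(1-h)^2(h-B)$. By Claim~\ref{CLAIM:two-levels}, the other edges that meet $V_i$ contribute at most $\frac32(1-h)^2B+\kappa_{s_{i+1}}B^3$. Also, $P_{\cL_{i+1}}(\bx)+\kappa_{s_{i+1}}B^3\le\psi_{i+1}h^3$ by homogeneity. Hence (\ref{equ:objective}) is at most $g_{s_i}(\psi_{i+1},h)$.

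If $h\le1/2$, this bound is at most $f_{s_i}(\psi_{i+1})$. If $1/2\le h\le3/4$, it is at most $5/16$ by (\ref{equ:g}). If $h\ge3/4$, then Claim~\ref{CLAIM:third} shows that (\ref{equ:objective}) is at most $1/3+1/128$. The last two numbers are smaller than $3/8\le f_{s_i}(\psi_{i+1})$. So $\psi_i\le f_{s_i}(\psi_{i+1})$.

Conversely, let $h\le1/2$. Take a weighting that attains $\psi_{i+1}$ and multiply it by $h$. The ranks in $V_{i+1}$ play no role in $\cL_{i+1}$, so we may assume that they have equal weights. Give $V_i$ total weight $1-h\ge h$, with both sides equally weighted and with the positions weighted as in Claim~\ref{CLAIM:two-levels}. A product distribution meets both requirements. Then (\ref{equ:objective}) equals $g_{s_i}(\psi_{i+1},h)$. This proves the recursion.

Finally, add to $\cL$ all triples in $V_0$ with three different ranks. They form a blowup of $K_4^3$, whose Lagrangian is $3/8=\kappa_{s_0}$. The ranks in $V_0$ can be given equal weights without changing $P_{\cL}$. So the new $3$-graph has Lagrangian $\psi_0$.
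\end{proof}

\begin{claim}\label{CLAIM:derivative}
On $J$, for $s\in\{2,3\}$, we have
\[
19^{-3}\le f_s'\le8^{-3},\qquad 0\le(\log f_s')'\le1/2,\qquad\text{and}\qquad f_2<2/5 .
\]
\end{claim}
\begin{proof}[Proof of Claim~\ref{CLAIM:derivative}]
Writing $\rho=h/(1-h)\in[0,1]$, we have
\[
\frac{\partial g_s}{\partial h}=3(1-h)^2\left(\frac1{2s^2}-\rho+\psi\rho^2\right).
\]
The function $\rho-\psi\rho^2$ is increasing on $[0,1]$. So the maximizer is unique and is determined by $\rho-\psi\rho^2=1/(2s^2)$. As $1/7-1/98>1/8$, it satisfies $1/18\le\rho\le1/7$, that is, $1/19\le h\le1/8$.

The maximizer depends smoothly on $\psi$, with $d\rho/d\psi=\rho^2/(1-2\psi\rho)$. Hence $f_s'=h^3$ and
\[
0\le(\log f_s')'=\frac{3\rho}{(1+\rho)(1-2\psi\rho)}\le\frac{3\rho}{1-\rho}\le\frac12 .
\]
Lastly, $f_2\le\varphi_3(3/8,1/2)+\frac12\cdot8^{-3}=32/81+1/1024<2/5$.
\end{proof}

Both $f_2$ and $f_3$ are increasing contractions of $J$. Let $p_2<2/5$ and $p_3\ge4/9$ be their respective fixed points, and put $I=[p_2,p_3]$. Then $f_2(I)$ and $f_3(I)$ lie in $I$ and contain its left and right endpoint, respectively. For a word $\omega=s_1\dots s_n$, possibly empty, define
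\[
\Phi_\omega=f_2\circ f_{s_1}\circ\dots\circ f_{s_n}\quad\text{and}\quad I_\omega=\Phi_\omega(I).
\]
By Claim~\ref{CLAIM:derivative}, $I_\omega\subset[3/8,2/5]$ and $|I_\emptyset|\ge19^{-3}\cdot2/45>5\cdot10^{-6}$. This gives (a).

By the chain rule and Claim~\ref{CLAIM:derivative}, all $\psi,\psi'\in J$ satisfy
\[
\left|\log\Phi_\omega'(\psi)-\log\Phi_\omega'(\psi')\right|\le\frac{|J|}2\sum_{i\ge0}8^{-3i}<\log1.1 .
\]
Since $I_{\omega s}=\Phi_\omega(f_s(I))$, it follows that
\[
10^{-4}<\frac{19^{-3}}{1.1}\le\frac{|I_{\omega s}|}{|I_\omega|}\le1.1\cdot8^{-3}<\frac12 .
\]
As $\Phi_\omega$ is increasing, this proves (b).

For (c), note that the interval $\Phi_{s_1\dots s_n}(J)$ contains $I_{s_1\dots s_n}$, and it also contains a Lagrangian by Claim~\ref{CLAIM:recursion}. Its length tends to $0$ as $n\to\infty$. So the point in (c) is a limit of Lagrangians, and it lies in $\Pi^{(3)}$ by Theorem~\ref{THM:closure}.
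\end{proof}

\section{Proof of Theorem~\ref{THM:all-r}}\label{SEC:all-r}

\begin{proof}[Proof of Theorem~\ref{THM:all-r}]
Put $\alpha_r=2r!/r^r$ and $\theta_r=(1-1/r)^{r-1}$, so that $\alpha_r=\alpha_{r-1}\theta_r$. We use induction on $r$, starting from Theorem~\ref{THM:main}. Let $r\ge4$ and assume that $[\alpha_{r-1},1]\subset\Pi^{(r-1)}$.

Since $\varphi_r(0,c)=c\theta_r$, Lemma~\ref{LEMMA:pair} gives $[\alpha_r,\theta_r]\subset\Pi^{(r)}$. Let $\gamma\ge\theta_r$ be the largest number with $[\alpha_r,\gamma]\subset\Pi^{(r)}$. By Lemma~\ref{LEMMA:pair} again, the image of $[\alpha_r,\gamma]\times[\alpha_{r-1},1]$ under $\varphi_r$ is an interval contained in $\Pi^{(r)}$. This interval contains $\varphi_r(\gamma,1)$. It also contains the number
\[
\varphi_r(\alpha_r,\alpha_{r-1})\le\alpha_r+\alpha_{r-1}\theta_r=2\alpha_{r-1}\theta_r\le\gamma,
\]
where we used $\alpha_{r-1}\le4/9$. The maximality of $\gamma$ forces $\varphi_r(\gamma,1)\le\gamma$, and so $\gamma=1$ by (\ref{equ:increase}).
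\end{proof}

\section{Concluding remarks}\label{SEC:remarks}

For every $r\ge3$, the problem of classifying jumps and non-jumps is now confined to the interval $[r!/r^r,2r!/r^r)$.

$\bullet$
Theorem~\ref{THM:main} also applies to uniform Tur\'an densities. King, Piga, Sales and Sch\"ulke \cite{KPSS25} proved that the Lagrangian of every finite palette is the uniform Tur\'an density of a finite family of $3$-graphs. Choosing $m$ of the six orderings of each edge of a $3$-graph $\cH$ gives a palette with Lagrangian $m\lambda(\cH)/6$ (see \cite{LL26}). The intervals $\frac m6[4/9,1]$ with $m\in[6]$ cover $[2/27,1]$. Hence the uniform Tur\'an densities of finite families of $3$-graphs are dense in $[2/27,1]$.

$\bullet$
Let $\alpha^*$ be the least number with $[\alpha^*,1]\subset\Pi^{(3)}$. By \cite{BT11} and Theorem~\ref{THM:main},
\[
8/27\le\alpha^*\le4/9-10^{-7}.
\]
What is $\alpha^*$? Claim~\ref{CLAIM:long} does not reach below $4/9$, because it fills the parts of the cone with $3$-graphs whose Lagrangians can be arbitrarily close to $4/9$.

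$\bullet$
Our argument does not address Erd\H{o}s' question of whether $2/9$ is a jump for $3$-graphs.

\begin{thebibliography}{99}

\bibitem{BT11}
R.~Baber and J.~Talbot.
Hypergraphs do jump.
{\em Combin. Probab. Comput.}, 20:161--171, 2011.

\bibitem{BS84}
W.~G. Brown and M.~Simonovits.
Digraph extremal problems, hypergraph extremal problems, and the densities of graph structures.
{\em Discrete Math.}, 48:147--162, 1984.

\bibitem{CHM97}
C.~A. Cabrelli, K.~E. Hare, and U.~M. Molter.
Sums of Cantor sets.
{\em Ergodic Theory Dynam. Systems}, 17:1299--1313, 1997.

\bibitem{dC83}
D.~de~Caen.
Extension of a theorem of Moon and Moser on complete subgraphs.
{\em Ars Combin.}, 16:5--10, 1983.

\bibitem{E64}
P.~Erd\H{o}s.
On extremal problems of graphs and generalized graphs.
{\em Israel J. Math.}, 2:183--190, 1964.

\bibitem{FF84}
P.~Frankl and Z.~F\"uredi.
An exact result for $3$-graphs.
{\em Discrete Math.}, 50:323--328, 1984.

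\bibitem{FPRT07}
P.~Frankl, Y.~Peng, V.~R\"odl, and J.~Talbot.
A note on the jumping constant conjecture of Erd\H{o}s.
{\em J. Combin. Theory Ser. B}, 97:204--216, 2007.

\bibitem{FR84}
P.~Frankl and V.~R\"odl.
Hypergraphs do not jump.
{\em Combinatorica}, 4:149--159, 1984.

\bibitem{GS26}
B.~Gillott and B.~R. Shaw.
A note on hypergraph non-jumps.
arXiv:2612.05804, 2026.

\bibitem{G16}
C.~Grosu.
On the algebraic and topological structure of the set of Tur\'an densities.
{\em J. Combin. Theory Ser. B}, 118:137--185, 2016.

\bibitem{H47}
M.~Hall, Jr.
On the sum and product of continued fractions.
{\em Ann. of Math.}, 48:966--993, 1947.

\bibitem{HLLMZ}
J.~Hou, H.~Li, X.~Liu, D.~Mubayi, and Y.~Zhang.
Hypergraphs with infinitely many extremal constructions.
{\em Discrete Anal.}, 2023.

\bibitem{HLYZ}
J.~Hou, H.~Li, C.~Yang, and Y.~Zhang.
Generating non-jumps from a known one.
arXiv:2208.00794, 2022.

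\bibitem{KPSS25}
D.~King, S.~Piga, M.~Sales, and B.~Sch\"ulke.
On possible uniform Tur\'an densities.
arXiv:2504.21220, 2025.

\bibitem{LL26}
H.~Li and X.~Liu.
On the structure of uniform Tur\'an densities.
arXiv:2610.07049, 2026.

\bibitem{LLM26}
H.~Li, X.~Liu, and D.~Mubayi.
The complete structure of possible Tur\'an densities in large uniformities.
Preprint, 2026; as cited in \cite{LL26}.

\bibitem{L19}
X.~Liu.
Cancellative hypergraphs and Steiner triple systems.
arXiv preprint, 2019.

\bibitem{LM26}
X.~Liu and D.~Mubayi.
The number $4/9$ is a non-jump for $3$-graphs.
arXiv:2605.13567, 2026.

\bibitem{LP26}
X.~Liu and O.~Pikhurko.
Intervals of hypergraph Tur\'an densities.
arXiv:2605.25914, 2026.

\bibitem{P14}
O.~Pikhurko.
On possible Tur\'an densities.
{\em Israel J. Math.}, 201:415--454, 2014.

\bibitem{S25}
B.~R. Shaw.
Minimal hypergraph non-jumps.
arXiv:2506.09620, 2025.

\bibitem{YP}
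Z.~Yan and Y.~Peng.
Non-jumping Tur\'an densities of hypergraphs.
arXiv:2112.14943.

\end{thebibliography}
\end{document}
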